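# The null energy condition forbids causal bubbles: the Penrose and Hawking theorems below Lipschitz regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $p<\infty$ there are Lorentzian metrics of class $W^{1,p}_{\rm loc}$ with causal bubbles or non-open chronological futures. We prove that in dimension $n\ge3$ and for $p\ge 50n$, the distributional null energy condition excludes these pathologies. The main step is an a priori bound on the redshift along achronal light rays that needs no pointwise bound on the Christoffel symbols. We then prove the Penrose and Hawking singularity theorems for such metrics, with no integrability assumption on the curvature. The Penrose theorem is new even for Lipschitz metrics.

## 1. Introduction

### Previous results

Chruściel and Grant [CG] showed that locally Lipschitz spacetimes are causally plain, whereas the light cones of Hölder metrics can "bubble". Grant, Kunzinger, Sämann and Steinbauer [GKSS] showed that $I^+(x)$ can then fail to be open, and can depend on the class of curves used to define it. These examples are built on the profile $|x|^\alpha$ with $\alpha<1$ arbitrary, so they occur in every $W^{1,p}_{\rm loc}$, $p<\infty$. Lipschitz regularity has therefore been regarded as the threshold for causality theory.

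This threshold has also limited the programme, begun in [HE, §8.4], of extending the singularity theorems to metrics with distributional curvature. After the $C^{1,1}$ theorems [KSSV, KSV], the best results known to me are the following.

* **Penrose's theorem** holds for $C^1$ metrics (Graf [Gr]). The Lipschitz case is left open in [CGHKS].
* **Hawking's theorem** holds for Lipschitz metrics (Calisti, Graf, Hafemann, Kunzinger and Steinbauer [CGHKS]; see also [BSC]).
* **Below Lipschitz**, Kunzinger, Reintjes, Steinbauer and Vega-González [KRSV] prove causal plainness and Hawking's theorem for $g\in W^{1,p}_{\rm loc}$, $p>2n$, provided the full Riemann tensor lies in $L^p_{\rm loc}$. Under that assumption the metric is $C^1$ in another atlas.

There are also synthetic singularity theorems [CM, CMM], whose hypotheses are optimal transport conditions rather than distributional inequalities. An example in [GS] shows that an energy condition imposed only where the metric is smooth does not prevent bubbling.

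### Setting

Let $(M,g)$ be a connected, time-oriented spacetime of dimension $n$, with $M$ smooth and
$$g\in W^{1,p}_{\rm loc},\qquad 50n\le p\le\infty .$$
Causal curves are locally Lipschitz. Norms refer to a background Riemannian metric, or to the Euclidean metric in a chart. In coordinates,
$$\operatorname{Ric}(g)=\partial\cdot\big(\mathcal A(g)\partial g\big)+\mathcal Q(g)(\partial g,\partial g)\tag{1}$$
with $\mathcal A,\mathcal Q$ smooth. Thus $\operatorname{Ric}(X,X)$ is a distribution for each local $W^{1,p}$ vector field $X$.

The *null energy condition* (NEC) says that this distribution is nonnegative whenever $X$ is everywhere null. The *strong energy condition* (SEC) says the same for causal $X$. By approximation, the SEC may equivalently be tested on smooth timelike fields.

The curvature need not be a measure. For example,
$$-2\,du\,dv+r(u)^2\big(e^{2f(u)}dx^2+e^{-2f(u)}dy^2\big),\qquad r''+f'^2r=0,\quad r>0,$$
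is a vacuum metric for every $f\in W^{1,p}$, and its curvature contains $f''$.

### New results

**Theorem A (no bubbles).** *Let $n\ge3$ and assume the NEC. If a future causal curve from $x$ to $y$ has a timelike tangent at one parameter value, then each of its neighbourhoods contains a future timelike piecewise $C^1$ curve from $x$ to $y$. Consequently $(M,g)$ is causally plain, push-up holds, and the sets $I^\pm(x)$ are open and independent of the class of curves used.*

A *null geodesic* is a curve $c$ with absolutely continuous, nonzero null tangent such that, for almost every $s$, the point $c(s)$ is a Lebesgue point of the Christoffel symbols and $\ddot c+\Gamma(\dot c,\dot c)=0$.

Since $\Gamma$ has no trace on a submanifold, we impose mean curvature bounds on a neighbourhood, following [CGHKS]. Let $S$ be a compact spacelike submanifold of codimension two and dimension $m$, possibly with boundary. For $\lambda>0$, call $S$ *$\lambda$-trapped* if there are

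* a smooth embedding $\Psi:S\times[-1,1]^2\to M$ with spacelike leaves $S_{\sigma,r}=\Psi(S,\sigma,r)$, such that $S_{0,0}=S$ and $\partial_\sigma\Psi$ is future timelike, and
* a continuous future timelike field $U$ on its image,

such that both null normals $\nu$ of the leaves, normalised by $g(\nu,U)=-1$, satisfy
$$\theta(\nu):=-q^{AB}g(\nu,\nabla_{\partial_A}\partial_B)\le -m/\lambda$$
almost everywhere in the image. Here $q$ is the induced metric on the leaves. If $g\in C^1$, every classical closed trapped surface with trivial normal bundle is $\lambda$-trapped for some $\lambda$.

**Theorem B (Penrose).** *Let $n\ge3$ and assume the NEC. Suppose that $M$ has a noncompact Cauchy hypersurface and a $\lambda$-trapped surface $S$ without boundary. Then there is a future causal curve*
$$c:[0,b)\to\partial J^+(S),\qquad c(0)\in S,\qquad b\le\lambda,$$
*which leaves every compact set as $s\to b$. It is a locally uniform limit of affinely parametrised null geodesics of $g$ whose speeds are uniformly bounded above and away from zero on compact subintervals.*

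*If $g$ is locally Lipschitz, then $c$ itself is a future inextendible, incomplete null geodesic in the sense of Filippov.*

**Theorem C (Hawking).** *Let $n\ge2$ and assume the SEC. Let $\Sigma$ be a smooth spacelike Cauchy hypersurface. Suppose that the leaves obtained by flowing $\Sigma$ along some smooth future timelike field have mean curvature at most $-(n-1)/\lambda$ almost everywhere near $\Sigma$. Then every future causal curve starting on $\Sigma$ has length at most $\lambda$.*

Here mean curvature is the divergence of the future unit normal.

I have not optimised the constant $50$. The range $p<50n$, including the Geroch–Traschen endpoint $p=2$ [GT], is not settled here. For $p<\infty$ the ray in Theorem B is obtained as a limit of geodesics, and I do not claim that it avoids the null set where $\Gamma$ is undefined.

### Idea of the proof

Let $F(t)$ be the earliest arrival time, at one fixed place, of a signal sent from another at time $t$. Bubbles are excluded by a uniform Lipschitz bound on $F$.

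Near a fastest ray with direction $L$, the NEC in the direction $L$ makes $g(L,L)$ almost superharmonic across the ray. The NEC in slightly tilted directions makes its transversal average almost concave in time. Together these give
$$F(t+d)+F(t-d)-2F(t)\le Cd^{1+\kappa}$$
for some $\kappa>0$. An induction on scales turns this into the Lipschitz bound. That bound also controls the redshift, which is what the focusing argument requires.

## 2. Smooth approximation

Let $\varrho_\delta\ge0$ be a standard even mollifier, and put $g_\delta=g*\varrho_\delta$ in a chart. The principal part of the Ricci tensor, with coefficients frozen at a Lorentzian form $a$, is given by
$$2\mathcal L_a(\partial^2g)_{ij}=a^{kl}\big(\partial_k\partial_ig_{lj}+\partial_k\partial_jg_{li}-\partial_k\partial_lg_{ij}-\partial_i\partial_jg_{kl}\big).\tag{2}$$
For nearby Lorentzian forms $a,b$, let $P(a,b)=(a^{-1}b)^{1/2}$. This depends smoothly on $a,b$, equals the identity when $a=b$, and satisfies $a(Pv,Pv)=b(v,v)$. Define
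$$R_\delta(x,v)=\big\langle \operatorname{Ric}(g)(X,X),\varrho_\delta(x-\cdot)\big\rangle,\qquad X(y)=P\big(g(y),g_\delta(x)\big)v .$$
The NEC gives $R_\delta(x,v)\ge0$ for $g_\delta(x)$-null $v$, and the SEC gives it for causal $v$.

The next lemma is a Friedrichs commutator estimate in the spirit of [Gr, CGHKS]. We write $\operatorname{avg}$ for an integral average.

**Lemma 1.** *Locally, for $|v|\le1$ and small $\delta$,*
$$\big|R_\delta(x,v)-\mathcal L_{g_\delta(x)}(\partial^2g_\delta(x))(v,v)\big|\le C\operatorname{avg}_{B_\delta(x)}|\partial g|^2,\tag{3}$$
*where $C$ depends only on the dimension and on bounds for $g$ and $g^{-1}$. For $p<\infty$, moreover,*
$$\sup_{|v|\le1}|R_\delta(\cdot,v)-\operatorname{Ric}(g_\delta)(v,v)|\to0\quad\text{in }L^{p/2}_{\rm loc}.$$

*Proof.* Insert (1) and integrate by parts. The terms in which no derivative falls on $\varrho_\delta$ are quadratic in $\partial g$. In the remaining term, replacing $g$ by $g_\delta(x)$ in the factor $\mathcal A(g)\,X\otimes X$ gives exactly the $\mathcal L$-term in (3).

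The difference in (3) is therefore an integral over $B_1$ of terms bilinear in $(f_1,f_1)$ or $(f_1,f_0)$, where
$$f_1(z)=\partial g(x+\delta z),\qquad f_0(z)=\delta^{-1}\big(g(x+\delta z)-g_\delta(x)\big).$$
The coefficients are continuous functions of $z$, $v$, $g(x+\delta z)$ and $g_\delta(x)$. Poincaré's inequality gives $\|f_0\|_{L^2}\le C\|f_1\|_{L^2}$, which proves (3).

The difference $\operatorname{Ric}(g_\delta)-\mathcal L_{g_\delta}(\partial^2g_\delta)$ is quadratic in $\partial g_\delta$. So $R_\delta-\operatorname{Ric}(g_\delta)$ is dominated by a multiple of the local maximal function of $|\partial g|^2$, which lies in $L^{p/2}$.

At an $L^2$-Lebesgue point $x$ of $\partial g$, we have $f_1\to\partial g(x)$ and $f_0\to\partial g(x)z$ in $L^2$. Hence $R_\delta-\operatorname{Ric}(g_\delta)$ converges at $x$, uniformly in $v$, to a limit determined by the 1-jet of $g$ at $x$. This limit vanishes for smooth metrics, hence for every 1-jet. Dominated convergence finishes the proof. ∎

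A *good approximation* of a spacetime of dimension $N\ge3$ consists of smooth Lorentzian metrics $g_k$ and continuous functions $E_k\ge0$ such that:

1. $g_k\to g$ locally uniformly and in $W^{1,N}_{\rm loc}$, and $E_k\to0$ in $L^N_{\rm loc}$;
2. $\operatorname{Ric}(g_k)(v,v)\ge-E_k|v|^2$ for all $g_k$-null $v$;
3. each point has a chart in which $\operatorname{avg}_{B_r}(|\partial g_k|^2+E_k)\le Cr^{-0.04}$ for all balls $B_r$ and all $k$.

**Lemma 2.** *If $n\ge3$ and the NEC holds, then $g$ has a good approximation. If the SEC holds, then $(M\times\mathbb R,\,g+dz^2)$ has a good approximation of the form $g_k+dz^2$. In both cases $|g_k-g|$ can be kept below any prescribed positive continuous function.*

*Proof.* All convergence statements below use $p=50n$. Take a locally finite partition of unity $\chi_i$ with compact supports in charts. Put $g_k=\sum_i\chi_ig^{(i)}$, where $g^{(i)}$ is the mollification in chart $i$ at scale $\min(1/k,\delta_i)$. Choosing the $\delta_i$ small gives the last assertion.

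On a compact set, for large $k$, all the scales equal $\delta=1/k$. There $g^{(i)}\to g$ uniformly and in $W^{1,p}$, and
$$\|g^{(i)}-g\|_{L^p}=O(\delta),\qquad \|\partial^2g^{(i)}\|_{L^p}=o(\delta^{-1}).$$
Thus $|g^{(i)}-g_k|\,|\partial^2g^{(i)}|\to0$ in $L^{p/2}$. Since $\sum\chi_i=1$, also $\partial^2g_k-\sum\chi_i\partial^2g^{(i)}\to0$ in $L^p$. With $v_i=P(g^{(i)},g_k)v$, it follows that
$$\sup_{|v|\le1}\Big|\operatorname{Ric}(g_k)(v,v)-\sum_i\chi_i\operatorname{Ric}(g^{(i)})(v_i,v_i)\Big|\to0\quad\text{in }L^{p/2}_{\rm loc}.$$

Let $E_k$ be the maximum of the negative part of $\operatorname{Ric}(g_k)(v,v)$ over $g_k$-null vectors with $|v|=1$, or over causal ones in the SEC case. By Lemma 1, $E_k\to0$ in $L^{p/2}_{\rm loc}$. Property 3 follows from Hölder's inequality, since $2n/p=0.04$.

Finally, null vectors of $g_k+dz^2$ project to causal vectors of $g_k$, and properties 1 and 3 pass to the product. ∎

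## 3. The redshift estimate

In this section $N\ge3$ and $g$ is a **smooth** metric on $\mathbb R^N$ with $|g-\eta|\le\varepsilon_1$. Here $\eta$ is the Minkowski metric and $\varepsilon_1=\varepsilon_1(N)$ is small. Write $x=(x^0,\mathbf x)$ and $T=\partial_0$. Causal curves parametrised by $t=x^0$ have $|\dot c|\le2$, and the causal relation $\le$ is closed. The *duration* of a pair $x\le y$ is $y^0-x^0$.

Call $g$ *admissible* on $\Omega$ if there is a function $E\ge0$ with $\operatorname{Ric}(v,v)\ge-E|v|^2$ for null $v$ over $\Omega$, and
$$\operatorname{avg}_{B_r(x)}\big(|\partial g|^2+E\big)\le r^{-0.04}\quad\text{whenever }B_r(x)\subset\Omega .$$
Admissibility is preserved by translations, by time reflection, and by the rescalings $g\mapsto g(R\,\cdot)$ with $R\le1$. By Morrey's Dirichlet growth theorem it gives a universal interior $C^{0.98}$ bound on $g$.

### 3.1 A short piece of a fastest ray

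**Lemma 3.** *For each $K\ge1$ there are $C,\delta_0>0$, depending only on $N$ and $K$, with the following property. Let $g$ be admissible on $B_{10}$ and let $\delta\le\delta_0$. Let $\gamma:I=[t_1,t_2]\to B_5$ be a smooth achronal null curve parametrised by $t$, with $\ell:=|I|\in[\delta^{0.37},2\delta^{0.37}]$.*

*Then for every real $v$ with $|v|\le K\delta^{0.978}$ there is $v'$ with $|v'-v|\le\delta$ such that, for both signs,*
$$\gamma(t_1)\pm vT\ \le\ \gamma(t_2)+\big(\pm v'+C\ell\,\delta^{0.98}\big)T .$$

*Proof.* **Step 1: the ray is almost straight.** The argument is of Calabi–Hartman type [CH]. Let $I'\subset I$ be a subinterval, and let $g'$ be the value of $g$ at the initial point of $\gamma|_{I'}$. Write the chord of $\gamma|_{I'}$ as $aL'+bT$, where $a>0$ and $L'$ is $g'$-null with time component $1$.

Along the curve and the chord, $|g-g'|\le C|I'|^{0.98}$. Hence $b\le C|I'|^{1.98}$, since otherwise the chord would be $g$-timelike, contrary to achronality. The vector $\dot\gamma-L'$ has time component zero, so
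$$\tfrac12\int_{I'}|\dot\gamma-L'|^2\le\int_{I'}g'(\dot\gamma,\dot\gamma)-2b\,g'(T,L')\le C|I'|^{1.98}.$$
By Campanato's criterion, $\dot\gamma$ has bounded $C^{0.49}$ seminorm.

Let $\bar g$ and $L$ be $g'$ and $L'$ for $I'=I$. Then
$$|\dot\gamma-L|\le C\ell^{0.49}\le C\delta^{0.18}.\tag{4}$$

**Step 2: freezing and averaging.** Within distance $\ell$ of $\gamma$, admissibility gives
$$|g-g_\delta|\le C\delta^{0.98},\qquad|\partial g_\delta|\le C\delta^{-0.02},\qquad|\partial^2g_\delta|\le C\delta^{-1.02},\qquad|g_\delta-\bar g|\le C\delta^{0.18}.$$
Let $\zeta$ be a $\bar g$-null vector of bounded size. Applying (3) to $P(g_\delta(x),\bar g)\zeta$ gives
$$\mathcal L_{\bar g}(\partial^2g_\delta)(\zeta,\zeta)\ge-C\delta^{-0.04}-C\delta^{0.18-1.02}\ge -C\delta^{-0.84}.$$

For $|Y|\le\ell$, put $G(Y)=\operatorname{avg}_I\,g_\delta(\gamma(t)+Y)$. Then $G$ obeys the same derivative bounds as $g_\delta$, and
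$$\mathcal L_{\bar g}(\partial^2G)(\zeta,\zeta)\ge-C\delta^{-0.84},\qquad|\partial_L\partial G|\le C\delta^{-0.84}.\tag{5}$$
For the second bound, write $L=\dot\gamma+(L-\dot\gamma)$. The first part is a total derivative and contributes $O(\delta^{-0.02}/\ell)$. The second is controlled by (4).

**Step 3: superharmonicity across the ray.** Let $\Pi=\{X:X^0=0,\ \bar g(X,L)=0\}$, a spacelike subspace of dimension $N-2\ge1$. Let $\underline L$ be the $\bar g$-null vector orthogonal to $\Pi$ with $\bar g(L,\underline L)=-1$. Then
$$\bar g^{ij}\partial_i\partial_j=\Delta_\Pi-2\partial_L\partial_{\underline L}.$$
By (2), every term of $2\mathcal L_{\bar g}(\partial^2G)(L,L)$ other than $-\Delta_\Pi G(L,L)$ contains $\partial_L$. So (5) gives $\Delta_\Pi G(L,L)\le C\delta^{-0.84}$.

Put $w=\delta^{0.91}$. Let $\psi$ be a standard $\bar g$-radial mollifier on $\Pi$ at scale $w$, and set
$$\tilde G(Y)=\int_\Pi G(Y+X)\psi(X)\,dX .$$
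Since $w^2\delta^{-0.84}=\delta^{0.98}$, the mean value inequality yields
$$\tilde G(0)(L,L)\le G(0)(L,L)+C\delta^{0.98}.\tag{6}$$

**Step 4: concavity in time.** The tensor $\tilde G$ also satisfies (5). For unit $e_1\in\Pi$, it satisfies in addition
$$|\partial_{e_1}\partial\tilde G|\le C\delta^{-0.02}/w=C\delta^{-0.93}.$$
Put $\mu=-1/(2\bar g(L,T))$, which is close to $1/2$. The null covector $\xi=-2\mu\,\bar g(L,\cdot)$ annihilates $L$ and $\Pi$, and $\xi(T)=1$. With $\tilde G''=\partial_T^2\tilde G$ we therefore have
$$\partial_i\partial_j\tilde G=\xi_i\xi_j\,\tilde G''+O(\delta^{-0.93}).$$

Take a $\bar g$-unit vector $e_1\in\Pi$ and consider the null vectors
$$\zeta_\pm=L\pm\vartheta e_1+\tfrac12\vartheta^2\underline L,\qquad \vartheta^2=\delta^{0.045}.$$
We have $\xi(\zeta_\pm)=\mu\vartheta^2$ and $\vartheta^4|\tilde G''|\le C\delta^{-0.93}$. So (2) gives
$$2\mathcal L_{\bar g}(\partial^2\tilde G)(\zeta_\pm,\zeta_\pm)=-4\mu^2\vartheta^2\,\tilde G''(L\pm\vartheta e_1,L)+O(\delta^{-0.93}).$$
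Adding the two signs and using (5), we get $\tilde G''(L,L)\le C\delta^{-0.975}$. Since $v^2\delta^{-0.975}\le K^2\delta^{0.981}$, this and (6) give
$$\big[\tilde G(vT)+\tilde G(-vT)-2G(0)\big](L,L)\le C\delta^{0.98}.\tag{7}$$

**Step 5: competing rays.** Choose a smooth $\phi:I\to[0,1]$ that vanishes at the endpoints, equals $1$ outside two end intervals of length $\delta^{0.46}$, and has $|\dot\phi|\le C\delta^{-0.46}$. Then
$$\int_I|\dot\phi|\le C,\qquad\int_Iw^2\dot\phi^2\le C\ell\,\delta^{0.99}.$$

Let $\Phi(a,V)$ be the number $f$ for which $V+fT$ is future null for the form $a$. It is smooth for $a$ near $\eta$ and $V$ with nonzero spatial part. At a future $a$-null $V$ it vanishes, and its differential is
$$(a',V')\mapsto\frac{a'(V,V)+2a(V,V')}{-2a(V,T)} .$$

For $X\in\operatorname{supp}\psi$ and either sign, define a curve $c$ and a function $u=u_\pm(\cdot\,;X)$ by
$$c=\gamma+\phi X+uT,\qquad \dot u=\Phi\big(g(c),\dot\gamma+\dot\phi X\big),\qquad u(t_1)=\pm v .$$
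Then $c$ is a future null curve from $\gamma(t_1)\pm vT$ to $\gamma(t_2)+u(t_2)T$.

As long as $|u\mp v|\le\delta$, we have $|g(c)-g(\gamma)|\le Cw^{0.98}$. Taylor expansion at $(g(\gamma),\dot\gamma)$, together with (4), gives
$$\dot u=\mu\,\big(g(c)-g(\gamma)\big)(L,L)+\dot\phi\,\alpha_t(X)+O\big(\delta^{0.18}w^{0.98}+w^2\dot\phi^2\big).\tag{8}$$
Here $\alpha_t(X)=-g_\gamma(\dot\gamma,X)/g_\gamma(\dot\gamma,T)$ is linear in $X$. It is $O(\delta^{0.18}w)$ because $\bar g(L,X)=0$. Integrating (8),
$$|u\mp v|\le C\big(\ell w^{0.98}+\delta^{0.18}w+\ell\delta^{0.99}\big)\le C\delta^{1.09}<\delta .$$
So $|u\mp v|\le\delta$ and (8) hold on all of $I$.

In (8) we may replace $g(c)-g(\gamma)$ by $g_\delta(\gamma+\phi X\pm vT)-g_\delta(\gamma)$, with error $O(\delta^{0.98})$. After integrating over $I$ we may replace $\phi$ by $1$ in this expression, with error $O(\delta^{0.46}w^{0.98})=O(\ell\delta^{0.98})$. The term $\alpha_t(X)$ has $\psi$-average zero. Hence
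$$\int u_\pm(t_2;X)\psi(X)\,dX=\pm v+\ell\mu\big[\tilde G(\pm vT)-G(0)\big](L,L)+O(\ell\delta^{0.98}).$$

For each sign separately, choose $X$ so that $u_\pm:=u_\pm(t_2;X)$ is at most its average. By (7), $u_++u_-\le C\ell\delta^{0.98}$. Then $v'=(u_+-u_-)/2$ has the required properties. ∎

### 3.2 Induction on scales

For $\Lambda\ge1$, call a pair $x\le y$ *$\Lambda$-stable* if $x+sT\le y+\Lambda sT$ for all sufficiently small $s>0$. Stability constants multiply under concatenation.

Suppose that all causal pairs in an open ball $B$ are $\Lambda$-stable. Then, provided all points involved lie in $B$,
$$x\le y,\ s\ge0\quad\Longrightarrow\quad x+sT\le y+\Lambda sT,\tag{9}$$
and, for $e\ge0$,
$$z_j\le z_{j+1}+eT\ \ (0\le j<i)\quad\Longrightarrow\quad z_0\le z_i+\Lambda ie\,T.\tag{10}$$
Indeed, the set of $s$ for which (9) holds is closed, and by stability it extends to the right of each of its points. Statement (10) follows from (9) by downward induction on $j$.

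**Proposition 4.** *There is $\varepsilon_0=\varepsilon_0(N)>0$ such that, if $|g-\eta|\le\varepsilon_0$ and $g$ is admissible on $B_{101}$, then:*

*(a) every causal pair in $B_{1/2}$ is $2$-stable;*

*(b) along an affinely parametrised achronal null geodesic in $B_{1/2}$, the frequency $\omega=-g(\dot c,T)$ varies by at most a factor of $2$.*

*Proof.* (a) Let $\mathsf P_j$ be the statement that all pairs $x\le y$ with $|x|<101-100\cdot2^{-j}$ and duration at most $2^{-j}$ are $2$-stable. It suffices to prove $\mathsf P_0$.

Since $g$ is smooth, there is $A=A(g)$ such that, for $c$ causal in $B_{110}$ and $s>0$ small, the curve $c(t)+se^{A(t-x^0)}T$ is causal. So $\mathsf P_j$ holds for large $j$. We show that $\mathsf P_{j+1}$ implies $\mathsf P_j$.

After translating and rescaling, $g$ is admissible on $B_{50}$, and pairs starting in $B_{50}$ with duration at most $1/2$ are $2$-stable. We must show that a pair $0\le y$ with $y^0\le1$ is $2$-stable. By subdividing causal curves, all causal pairs in $B_{10}$ are $\Lambda$-stable with $\Lambda=2^{40}$.

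Define
$$F(t)=\min\{t':(t,\mathbf 0)\le(t',\mathbf y)\},\qquad\text{so that}\qquad F(t)=t+|\mathbf y|+O(\varepsilon_0).\tag{11}$$
It suffices to prove $F(d)\le F(0)+2d$ for small $d>0$. If $|\mathbf y|\le1/4$, then $F(0)\le1/2$ and this is already known. Assume $|\mathbf y|>1/4$.

*Claim.* There are $C$ and $d_0$, depending only on $N$, such that
$$F(t+d)+F(t-d)-2F(t)\le Cd^{1+\kappa}\qquad(|t|\le1,\ 0<d\le d_0),\tag{12}$$
where $\kappa=1/489$.

Write $d=\delta^{0.978}$, so that $d^{1+\kappa}=\delta^{0.98}$. By minimality, $(t,\mathbf 0)$ and $(F(t),\mathbf y)$ are joined by an achronal null geodesic. It lies in $B_5$ and has duration in $[1/8,2]$. Divide it by points $x_0,\dots,x_{i_*}$ into pieces of equal duration $\ell\in[\delta^{0.37},2\delta^{0.37}]$.

Use Lemma 3 with $K=2\Lambda$, and let $e=C\ell\delta^{0.98}$ be its error term. For small $\delta$,
$$i_*e\le 2C\delta^{0.98}\le d.$$
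Put $v_0=d$ and $v_{i+1}=v_i'$. If $|v_j|\le2\Lambda d$ for all $j<i$, then Lemma 3 and (10) give
$$x_0\pm dT\le x_i+(\pm v_i+\Lambda ie)T.\tag{13}$$
In particular $x_0-dT$ precedes both points on the right. By (9),
$$x_0\le x_i+(\pm v_i+\Lambda ie+\Lambda d)T .$$
Achronality forces both coefficients to be nonnegative, so $|v_i|\le2\Lambda d$. The construction therefore continues up to $i=i_*$, where (13) says
$$F(t\pm d)\le F(t)\pm v_{i_*}+\Lambda i_*e .$$
Adding these two inequalities proves the claim.

Now fix $t\in[0,1/4]$ and set $Q(d)=(F(t)-F(t-d))/d$. Applying (12) at $t-d$ gives $Q(d)\le Q(2d)+Cd^\kappa$. Let $d\le D\le\min(d_0,1/4)$, and double $d$ until it lies in $[D,2D]$. By (11),
$$Q(d)\le1+C\varepsilon_0/D+CD^\kappa .$$
The constants do not depend on $\varepsilon_0\le\varepsilon_1$. Choose first $D$ and then $\varepsilon_0$ so that the right side is at most $2$. Taking $t=d$ completes the induction.

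(b) Let $c$ run from $x$ to $y$. Solving $\dot u_s=\Phi(g(c+u_sT),\dot c)$ with initial value $s$ gives a variation $c+u_sT$ through null curves. Its variation field $V$ has $g(V,\dot c)$ constant, because $c$ is a geodesic. So the final value of $u_s$ is $s\,\omega(x)/\omega(y)+o(s)$.

Use the curve with parameter $-s<0$ and apply (9) with $\Lambda=2$. This gives
$$x\le y+\big(2-\omega(x)/\omega(y)+o(1)\big)sT .$$
Achronality implies $\omega(x)\le2\omega(y)$. Time reflection gives the other inequality. ∎

## 4. Proof of Theorem A

We prove the conclusion for every spacetime that has a good approximation.

Around a given point, choose coordinates in which $g(0)=\eta$, and dilate them. For all large $k$, the metric $g_k$ is then admissible on $B_{101}$ and $\varepsilon_0$-close to $\eta$ on $B_{102}$. Extend it to $\mathbb R^N$ by interpolating to $\eta$ outside $B_{101}$. The extension is irrelevant, because causal curves between points of $B_{1/2}$ stay in $B_3$. Proposition 4 applies to these $g_k$. We call such a chart *adapted*.

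Write $\le_k$ for the causal relation of $g_k$. Write $x\prec y$ if a future $g$-timelike piecewise $C^1$ curve runs from $x$ to $y$. The relation $\prec$ is open.

*Claim.* If a future $g$-causal curve in $B_{1/20}$ runs from $x$ to $y$, then $x\prec y+sT$ for all small $s>0$.

Fix a small $\sigma>0$. Choose $k$ with $|g_k-g|\le\sigma^2$ on $B_3$. Choose $\Delta\le1/2$ so that $g$ oscillates by at most $\sigma^2$ on balls of radius $4\Delta$ there. Convexity of the cones gives:

(∗) If a curve of duration at most $\Delta$ from $z$ to $z'$ is causal for $g$ or for $g_k$, then the straight segment from $z$ to $z'+\sigma\Delta T$ is timelike for both metrics.

Cut the given curve into at most $1/\Delta$ pieces of duration at most $\Delta$. By (∗) and (10) with $\Lambda=2$, we get $x\le_ky_0:=y+2\sigma T$.

Put $z_0=x$. Given $z_j\le_ky_j$, follow a $g_k$-causal curve from $z_j$ to $y_j$ for time $\Delta$, or until it reaches $y_j$. Call the point reached $z_j'$, and set
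$$z_{j+1}=z_j'+\sigma\Delta T,\qquad y_{j+1}=y_j+2\sigma\Delta T .$$
Stop if $z_j'=y_j$. Otherwise $z_{j+1}\le_ky_{j+1}$ by (9), and the duration has decreased by $(1-\sigma)\Delta$.

The process therefore stops within $1/\Delta$ steps, without leaving $B_{1/2}$. By (∗), the polygon through the $z_j$ is $g$-timelike. It ends at $y+sT$ with $0<s\le4\sigma$. Since $\sigma$ is arbitrary, the claim follows.

By openness of $\prec$, the claim shows that $x\le y\prec z$ implies $x\prec z$ when the causal curve is short. Subdividing and working backwards from $y$ removes this restriction. By time reflection, $x\prec y\le z$ also implies $x\prec z$.

If a causal curve has a timelike tangent at one parameter, then a short chord there is timelike. So its endpoints are related by $\prec$. The argument applies inside any open subset of $M$, which proves the first assertion of Theorem A. That assertion gives push-up, and shows that $I^+(x)$ equals the open set $\check I^+(x)=\{y:x\prec y\}$; compare [GKSS, Lemma 2.7].

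Finally, let $\Omega$ be an open neighbourhood of $x$. Appending short timelike segments shows that $\check I^+(x,\Omega)$ is dense in $J^+(x,\Omega)$ and equals its interior. The two sets thus have the same boundary, and likewise for pasts. This is causal plainness. ∎

## 5. Focusing

In this section $(M,g)$ has dimension $N=m+2$ and a good approximation. We assume that the background metric is complete, and that there is a smooth function $t$ with
$$dt(v)\ge|v|\quad\text{for all future causal vectors of }g\text{ and of every }g_k.\tag{14}$$
Then future causal curves starting in a compact set have uniformly bounded length while $t\le\bar t$. By the limit curve theorem [CG, Sä], $J^+$ of a compact set is closed, and $g_k$-causal curves with convergent endpoints subconverge to $g$-causal or constant curves. We write $I_k^+$ and $J_k^+$ for futures with respect to $g_k$.

**Proposition 5.** *Let $S$ be $\lambda$-trapped, and let $q\in\partial J^+(S)\setminus(S\cup J^+(\partial S))$. Then there are null geodesics $c_j:[0,s_j]\to M$ of $g$ and parameters $(\sigma_j,r_j)\to0$ such that:*

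* *$s_j\le\lambda$ and $c_j(s_j)\to q$;*
* *$\dot c_j(0)$ is a normalised null normal of $S_{\sigma_j,r_j}$, and $c_j$ avoids $I^+(S_{\sigma_j,r_j})$;*
* *$C(\bar t)^{-1}\le|\dot c_j|\le C(\bar t)$ wherever $t\le\bar t$, with $C(\bar t)$ independent of $j$ and $q$.*

*Proof.* Fix a small neighbourhood $W$ of $q$ and a small $\sigma_0>0$. It suffices to construct one such geodesic that ends in $\overline W$ and has $|\sigma|,|r|\le\sigma_0$. We may assume that, for large $k$, the set $\overline W$ misses these leaves and the $g_k$-causal futures of their boundaries.

**Step 1: generators fill an open set.** By Section 4, $q\in I^+(S_{-\sigma_0,0})$. Also $q\notin J^+(S_{\sigma_0,0})$, since otherwise $q$ would lie in the open set $I^+(S)$.

The first relation is realised by a piecewise $C^1$ timelike curve, so it is stable under perturbation. The second is stable by the limit curve theorem. Hence there are an open set $W'$ with $q\in W'\subset W$ and a number $r_0\in(0,\sigma_0)$ such that
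$$W'\subset I_k^+(S_{-\sigma_0,r})\setminus J_k^+(S_{\sigma_0,r})\qquad(|r|\le r_0,\ k\text{ large}).$$

Normalise the $g_k$-null normals of the leaves using smooth fields that converge uniformly to $U$. Their expansions $\theta_k$ converge to $\theta$ in $L^m$ on the image of $\Psi$. Let $\mathcal B=S^\circ\times(-\sigma_0,\sigma_0)\times\{\pm\}$, with a fixed smooth finite measure $d\beta$. By Fubini's theorem there are $r_k\in[-r_0,r_0]$ such that, on the leaves $S_\sigma:=S_{\sigma,r_k}$,
$$\int_{\mathcal B}(\theta_k/m+1/\lambda)_+^m\,d\beta\to0.\tag{15}$$

For $\beta\in\mathcal B$, let $c_\beta$ be the corresponding normal null $g_k$-geodesic from $S_\sigma$. Fix $\bar t$ larger than the values of $t$ on $W$ and on the image of $\Psi$. Let $s_*(\beta)$ be the supremum of those $s$ for which $c_\beta([0,s])$ avoids $I_k^+(S_\sigma)$ and lies in $\{t\le\bar t\}$, with $s_*=0$ if there are none. Call these segments *generators*.

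The generators cover $W'$. Indeed, given $x\in W'$, take the largest $\sigma\le\sigma_0$ with $x\in J_k^+(S_\sigma)$. Then $|\sigma|<\sigma_0$ and $x\notin I_k^+(S_\sigma)$. So $x$ lies on a generator [ON, Ch. 10].

Generators are achronal, have bounded length, and lie in a fixed compact set $\mathcal K$. Cover $\mathcal K$ by the balls $B_{1/2}$ of finitely many adapted charts. Proposition 4(b), applied a bounded number of times, gives for large $k$
$$C(\bar t)^{-1}\le|\dot c_\beta|\le C(\bar t),\qquad\text{and hence}\qquad s_*\le C.\tag{16}$$
The same argument bounds the speed below any level of $t$, with a constant depending only on that level.

**Step 2: a volume estimate.** This is a null version of volume comparison under integral Ricci bounds; compare [PW].

Let $\mathcal E(\beta,s)=c_\beta(s)$. Let $Y_\beta(s)^m$ be the ratio of the transported area element of $S_\sigma$ to the initial one. There are no focal points before $s_*$, so $Y_\beta>0$ there. The products of $\dot c_\beta$ with the derivatives of $\mathcal E$ are constant in $s$. They vanish in the leaf directions and are comparable to $-1$ in the $\sigma$ direction. So the Jacobian of $\mathcal E$ is comparable to $Y_\beta^m$, uniformly in $k$.

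The multiplicity of $\mathcal E$ on $\{0<s<s_*\}$ is uniformly bounded. To see this, suppose that two generators meet at interior points. They have the same $\sigma$, because $S_{\sigma'}\subset I_k^+(S_\sigma)$ for $\sigma'>\sigma$. They have the same direction there, because otherwise cutting the corner would put their continuations in $I_k^+(S_\sigma)$. So their initial points lie on one null geodesic of bounded length. The leaves are compact, embedded and uniformly spacelike, so a causal curve needs a definite length to return to the same leaf. This bounds the number of initial points.

Consequently, for Borel $f\ge0$,
$$\int_{\mathcal B}\int_0^{s_*}f(c_\beta)\,Y_\beta^m\,ds\,d\beta\le C\int_{\mathcal K}f.\tag{17}$$

The Raychaudhuri equation and (16) give $\ddot Y_\beta\le CE_kY_\beta$, with $Y_\beta(0)=1$ and $\dot Y_\beta(0)=\theta_k/m$. Put
$$e(\beta)=(\theta_k/m+1/\lambda)_++C\int_0^{s_*}E_kY_\beta\,ds .$$
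Then
$$\dot Y_\beta\le-1/\lambda+e(\beta),\qquad Y_\beta(s)\le1-s/\lambda+s\,e(\beta).$$
By (15), Hölder's inequality and (17) with $f=E_k^m$, we have $\int e^m\,d\beta\to0$.

Discard the pairs $(\beta,s)$ with $s\ge\lambda$ or $e(\beta)\ge1/\lambda$. They satisfy $Y_\beta(s)\le Ce(\beta)$, so their image has volume tending to zero. Along the remaining generators $Y_\beta$ is nonincreasing. Discard also the pairs with $Y_\beta(s)<a_0$. For a small fixed $a_0>0$, their image has volume at most $Ca_0^m<\frac12\operatorname{vol}W'$.

The remaining pairs that map into $W'$ have measure bounded below, since their Jacobian is bounded above. By Fubini's theorem there are $s_k<\lambda$ and sets $\mathcal B_k\subset\mathcal B$, of measure bounded below, such that for $\beta\in\mathcal B_k$
$$s_k\le s_*(\beta),\qquad c_\beta(s_k)\in W',\qquad Y_\beta\ge a_0\ \text{ on }[0,s_k].$$
Thus (17) gives
$$\operatorname{avg}_{\mathcal B_k}\int_0^{s_k}f(c_\beta)\,ds\le C\int_{\mathcal K}f.\tag{18}$$

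**Step 3: passing to a geodesic of $g$.** We argue as in Fuglede's lemma [Fu]. Regard $\Gamma$ and $\Gamma_k$ as tensors by subtracting the background connection, and let $\ddot c$ denote the background acceleration. Give $\Gamma$ its Lebesgue values, and the value $0$ elsewhere.

Choose continuous tensors $\Gamma^{(i)}$ with $\|\Gamma-\Gamma^{(i)}\|_{L^2}\le4^{-i}$ near $\mathcal K$. By the Vitali–Carathéodory theorem there is a lower semicontinuous $f\in L^2$ that is infinite at the non-Lebesgue points of $\Gamma$ and satisfies
$$f\ge|\Gamma|+\sum_i2^i|\Gamma-\Gamma^{(i)}| .$$
By (18) and Chebyshev's inequality, we can select $c^k=c_\beta|_{[0,s_k]}$ with $\beta\in\mathcal B_k$ so that
$$\int f(c^k)^2\le C,\qquad\int|\Gamma_k-\Gamma|^2(c^k)\to0 .$$

By (16), the accelerations of the $c^k$ are bounded in $L^2$, and the $s_k$ are bounded away from zero. Rescale the parameter intervals linearly to a common limiting interval. A subsequence then converges in $C^1$ and weakly in $W^{2,2}$ to a null curve $c$. Fatou's lemma gives $\int f(c)^2\le C$, so $c(s)$ is a Lebesgue point for almost every $s$.

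For each $i$,
$$\|\ddot c^k+\Gamma^{(i)}(\dot c^k,\dot c^k)\|_{L^2}\le C2^{-i}+o(1).$$
Letting $k\to\infty$ and then $i\to\infty$ shows that $c$ is a geodesic of $g$.

It has affine length at most $\lambda$, ends in $\overline W$, and inherits the initial condition and the speed bounds. It avoids the chronological future of its initial leaf, because by Section 4 the contrary would persist for $c^k$ and $g_k$. ∎

## 6. The singularity theorems

A continuous spacetime with a Cauchy hypersurface is globally hyperbolic [Sä]. For any Riemannian metric, such a spacetime admits a smooth function $t$ with $dt(v)\ge2|v|$ on future causal vectors [BS, Mi].

Choose the background metric complete and so large that $|g(v,v)|\le\frac12|v|^2$. By Lemma 2 we may choose the $g_k$ so close to $g$ that (14) holds and $|g_k(v,v)|\le|v|^2$.

### Proof of Theorem B

We first repeat Penrose's topological argument. The flow of a smooth timelike field $V$ with $dt(V)=1$ identifies $M$ with $\mathbb R\times\Sigma_0$, where $\Sigma_0=\{t=0\}$. Let $\pi$ be the projection to $\Sigma_0$. By invariance of domain, $\pi$ maps the given Cauchy hypersurface homeomorphically onto $\Sigma_0$. So $\Sigma_0$ is connected and noncompact.

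Every flow line that meets $J^+(S)$ meets both $\partial J^+(S)$ and, by Theorem A, the open set $I^+(S)$. Thus $\pi(\partial J^+(S))=\pi(I^+(S))$ is nonempty and open. It follows that $\partial J^+(S)$ is noncompact. By (14), it contains points $q_j$ with $t(q_j)\to\infty$.

Apply Proposition 5 to each $q_j$. We obtain null geodesics $c_j:[0,s_j]\to M$ with $s_j\le\lambda$ and $t(c_j(s_j))\to\infty$. Their initial leaves converge to $S$, and they obey common speed bounds on each set $\{t\le\bar t\}$.

Pass to a subsequence along which, for every large integer $i$, the parameter where $t(c_j)=i$ converges to some $b_i$. By the speed bounds, the $b_i$ increase strictly to a limit $b\le\lambda$. By Arzelà–Ascoli, a further subsequence converges locally uniformly on $[0,b)$ to a causal curve $c$ with $c(0)\in S$ and $t(c(b_i))=i$. Hence $c$ leaves every compact set.

The chronological relation is open, and each $c_j$ avoids the chronological future of its initial leaf. So $c$ avoids $I^+(S)$, which is the interior of $J^+(S)$. Therefore $c$ lies in $\partial J^+(S)$.

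If $g$ is locally Lipschitz, the $\ddot c_j$ are locally uniformly bounded, so the convergence is in $C^1_{\rm loc}$. A Lebesgue value is a limit of averages, so it belongs to Filippov's essential convex hull. Hence each $(c_j,\dot c_j)$ is a Filippov solution of the geodesic equation. Filippov solutions are closed under locally uniform limits [Fi, §7], so $(c,\dot c)$ is one too. Its tangent is null and nonzero. ∎

### Proof of Theorem C

Let $x\in J^+(\Sigma)\setminus\Sigma$, and let $\tau$ be the supremum of the lengths of causal curves from $\Sigma$ to $x$.

The closed set $J^-(x)\cap\Sigma$ is compact. Otherwise, past causal curves from $x$ to $\Sigma$ would subconverge to a past inextendible causal curve avoiding the open set $I^-(\Sigma)$, which is impossible for a Cauchy hypersurface. In particular $\tau<\infty$, by (14). Choose a compact smooth domain $D\subset\Sigma$ containing $J^-(x)\cap\Sigma$ in its interior.

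We use the standard device of adding a dimension (see, for example, [Mi]). By Lemma 2, the spacetime $(M\times\mathbb R,\,g+dz^2)$ has the good approximation $g_k+dz^2$. The function $2t$ satisfies (14) on it.

Let $S=D\times\{0\}$. Sweep out a neighbourhood of $S$ by the given flow and by translation in $z$. Let $U$ be the future unit normal of the leaves in $M$. The normalised null normals in the product are $U\pm\partial_z$, and their expansion is the mean curvature of the leaves in $M$. So $S$ is $\lambda$-trapped, with $m=n-1$.

A point $(x,z)$ lies in $J^+(S)$ exactly when some causal curve from $D$ to $x$ has length at least $|z|$. Therefore
$$q=(x,\tau)\in\partial J^+(S)\setminus\big(S\cup J^+(\partial S)\big).$$
Along the geodesics given by Proposition 5 we have $\ddot z=0$ and $|\dot z|=1$. Their initial $z$-values tend to $0$, their final $z$-values tend to $\tau$, and their affine lengths are at most $\lambda$. Hence $\tau\le\lambda$. ∎
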